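# Graphs of bounded treewidth embed into every non-superreflexive Banach space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite connected weighted graph of treewidth less than $k$ embeds into every non-superreflexive Banach space with distortion $\exp(O(k^3\log k))$. The case of treewidth two answers the question of Johnson and Schechtman on series-parallel graphs. The theorem also strengthens the recent $L_1$ embedding theorem for bounded treewidth, and gives an explicit constant in that theorem.

## 1. Introduction

Graphs are finite and connected, have arbitrary positive edge lengths, and carry the shortest-path metric $d$. Banach spaces are real.

Johnson and Schechtman [JS, Remark 6] suggested the following problem, restated by Ostrovskii and Randrianantoanina [OR, Problem 1.10].

> Let $X$ be a non-superreflexive Banach space. Do all series-parallel graphs embed into $X$ with uniformly bounded distortion?

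More generally, [OR, Problem 1.11] asks whether there are a graph $H$ and a non-superreflexive space $X$ such that the $H$-minor-free graphs do not embed into $X$ with uniformly bounded distortion.

### Previous results

For an arbitrary non-superreflexive target, uniform embeddings were known for special families of series-parallel graphs. These include binary trees [Bo], binary diamond and Laakso graphs [JS], and diamond and Laakso graphs of arbitrary finite branching [OR]. Swift [Sw] treated the $\oslash$-powers of any fixed finitely branching bundle graph, with a bound depending on that graph.

More is known for the particular target $L_1$. Series-parallel graphs embed with bounded distortion [GNRS], and in fact with distortion $2$ [CJLV]. In 2026 OpenAI proved bounded distortion for graphs of bounded treewidth [O1] and for planar graphs [O2]. The proof in [O1] uses compactness and gives no explicit dependence on the treewidth.

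Embeddability into $L_1$ does not imply embeddability into all non-superreflexive spaces. There is a nonreflexive space of type $2$ [Ja], and the Hamming cubes do not embed into it with bounded distortion [BMW].

### New results

**Theorem 1.** *There is an absolute constant $C$ such that, for every $k\ge2$, every graph of treewidth less than $k$ embeds into every non-superreflexive Banach space with distortion at most $\exp(Ck^3\log k)$.*

This has the following consequences.

1. Series-parallel graphs have treewidth at most $2$. So the Johnson–Schechtman problem has a positive answer, with a constant independent of $X$. In particular, one constant works for all finite bundle graphs.
2. Graphs excluding a fixed planar minor have bounded treewidth [RS]. So no planar $H$ gives an example for [OR, Problem 1.11].
3. A single Banach space of type $2$ contains every class of bounded treewidth with bounded distortion.
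4. Taking $X=L_1$ gives the theorem of [O1] with an explicit constant.

We do not settle [OR, Problem 1.11] for nonplanar $H$.

### Method and credit

The starting point is Swift's construction [Sw, §5], which develops that of [OR]. Each branch of a bundle graph inherits an ordered set of coordinates. An independent coin decides whether the branch uses the beginning or the end of this set first. The outcomes of the coins are then written on successive blocks of an equal-signs-additive basis.

We attach such a coin to each dyadic interval of values of a Lipschitz function. The coin is tossed again whenever the values on a bag miss the interval. This arrangement is also related to the construction of Cheeger and Kleiner [CK]. It separates points in the *summing norm*, which is what allows an arbitrary non-superreflexive target. It takes the place of the Markov gluing of cuts and the flow theorem of [CKR] used in [O1].

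Several other ingredients appear in [O1], and we credit them to that paper:

- averaging two functions that have the same order on a bag, and perturbing the average in opposite directions;
- the quadratic invariant that controls these updates;
- freezing functions on parts of the tree, chosen either from the scales present in the bags or from a bounded list of earlier locations.

We prove everything we need about them. Our rule for maintaining the list, and its direct analysis in Sections 5 and 6, avoid compactness.

## 2. Preliminaries and a reduction

Fix $k\ge2$, a graph with vertex set $V$, and a tree decomposition with nonempty bags $B_t$ of size at most $k$. Thus every vertex and every edge lies in a bag, and the nodes whose bags contain a given vertex form a subtree. We use the standard separation property:

**(Sep)** If $s$ lies on the tree path from $t$ to $t'$, then every graph path from $B_t$ to $B_{t'}$ meets $B_s$.

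Attach a new leaf whose bag is a single vertex of the neighbouring bag, and make it the root. Write $t^-$ for the parent of $t$. A node counts as its own ancestor and descendant. The closed ball of radius $r$ about $x\in V$ is $\operatorname{Ball}(x,r)$.

The proof of Theorem 1 uses two published results.

**Fact A** (Brunel–Sucheston [BS1, BS2]; see [OR, §2.1]). *If $X$ is not superreflexive, there is a norm $\|\cdot\|_E$ on the finitely supported real sequences with the following properties. The resulting space is finitely representable in $X$. Inserting or deleting zero coordinates does not change the norm. Replacing two consecutive coordinates by their sum does not increase the norm.*

The cited theorem is stated for nonreflexive spaces. We apply it to a nonreflexive space finitely representable in $X$.

**Fact B** ([AGGNT], improving [KPR]). *There is $\eta\in(0,1]$ with $1/\eta=O(k)$ such that, for each $R>0$, the set $V$ has a random partition $P$ into parts of diameter less than $R$ satisfying*
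$$\Pr[\operatorname{Ball}(u,\eta R)\subseteq P(u)]\ge\tfrac12\qquad(u\in V).$$

Here $P(u)$ is the part containing $u$. The result applies because our graph has no $K_{k+1}$ minor.

Let $\mathcal S$ be the space of compactly supported step functions on $\mathbb R$. Besides the $L_1$ norm, it carries the summing norm
$$\|\mu\|_\Sigma=\max_x\Big|\int_{-\infty}^x\mu\Big|\le\|\mu\|_1 .$$
Call a pseudometric $\rho$ on $V$ **admissible** if
$$\rho(u,v)=\mathbb E\|F(u)-F(v)\|_\Sigma$$
for a random map $F:V\to\mathcal S$ with finitely many outcomes, each of which is $1$-Lipschitz for $\|\cdot\|_1$. Admissible pseudometrics are at most $d$, and they form a convex set.

**Theorem 2.** *There is an admissible $\rho$ with $\rho\ge \exp(-O(k^3\log k))\,d$.*

Theorem 1 follows from Theorem 2 and the next lemma, which abstracts the block construction of [OR, Sw].

**Lemma 3.** *If some admissible $\rho$ satisfies $\rho\ge cd$ with $0<c\le1$, then $V$ embeds into every non-superreflexive $X$ with distortion at most $129/c^2$.*

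*Proof.* Put $b=c/2$. Approximating the probabilities by rationals, we find maps $F_1,\dots,F_Q$, each $1$-Lipschitz for $\|\cdot\|_1$, such that
$$\frac1Q\sum_j\|F_j(u)-F_j(v)\|_\Sigma\ge b\,d(u,v)\qquad(u,v\in V).$$
Choose consecutive intervals $J_1,\dots,J_n$ that cover the supports of all $F_j(v)$ and on which all these functions are constant. Let $\Psi(v)$ be the concatenation, over $j=1,\dots,Q$, of the blocks
$$\Big(\int_{J_1}F_j(v),\ \dots,\ \int_{J_n}F_j(v),\ -\int_{\mathbb R}F_j(v)\Big).$$
Let $\varphi(q)=\|(1,-1,\dots,1,-1)\|_E$, with $q$ pairs. By Fact A, $\varphi$ is nondecreasing and subadditive. Fix $u\ne v$ and put $D=d(u,v)$.

Each block of $(\Psi(u)-\Psi(v))/D$ has sum zero and $\ell_1$ norm at most $2$. It is therefore a convex combination of differences of two distinct unit vectors. A concatenation of $Q$ such differences has norm at most $2\varphi(Q)$, as one sees by separating the blocks according to which sign comes first. By convexity,
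$$\|\Psi(u)-\Psi(v)\|_E\le2D\varphi(Q).$$

The $j$th block of $\Psi(u)-\Psi(v)$ has a partial sum $s_j$ with $|s_j|=\|F_j(u)-F_j(v)\|_\Sigma\le D$. At least $bQ/2$ indices have $|s_j|\ge bD/2$. Among them, some $q\ge bQ/4$ have $s_j$ of the same sign. By summing consecutive coordinates, reduce these $q$ blocks to $(s_j,-s_j)$ and all other blocks to zero.

The norm of the resulting vector is convex in each $s_j$, and by Fact A it is smallest at $s_j=0$. So moving each $s_j$ towards zero does not increase the norm. Hence
$$\|\Psi(u)-\Psi(v)\|_E\ge\frac{bD}2\varphi(q)\ge\frac{b^2D}{16}\varphi(Q),$$
where we used $\varphi(Q)\le\lceil Q/q\rceil\varphi(q)\le(8/b)\varphi(q)$.

Thus $\Psi$ has distortion at most $128/c^2$. Finite representability completes the proof. ∎

## 3. Monotone paths and shuffles

A **monotone path** is a map $\Gamma:\mathbb R\to\mathcal S$ such that, whenever $a\le b$, the function $\Gamma(b)-\Gamma(a)$ is nonnegative and has integral $b-a$. An example is $\Gamma(y)=y\mathbf 1_{[0,1]}$. Every monotone path is an isometry for $\|\cdot\|_1$.

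**Lemma 4 (merging).** *Suppose $f_1,f_2:V\to\mathbb R$ are both nondecreasing along some ordering of a nonempty set $A\subseteq V$. Put $\bar f=(f_1+f_2)/2$. For any monotone paths $\Gamma_1,\Gamma_2$, there is a monotone path $\Gamma$ with*
$$2\Gamma(\bar f(a))=\Gamma_1(f_1(a))+\Gamma_2(f_2(a))\qquad(a\in A).$$

*Proof.* If $a$ precedes $a'$, the right side increases from $a$ to $a'$ by a nonnegative function of integral $2(\bar f(a')-\bar f(a))$. So the formula defines $\Gamma$ consistently on $\bar f(A)$, with increments of the required kind. Interpolate affinely, and extend to the two unbounded intervals with derivative $\mathbf 1_{[0,1]}$. ∎

We use the two standard dyadic grids
$$\mathcal D_\chi=\big\{2^n\big([0,1]+i+(-1)^n\chi/3\big):n,i\in\mathbb Z\big\},\qquad\chi\in\{0,1\}.$$
Two intervals of the same grid are nested or have disjoint interiors. At each length $\ell=2^n$, the endpoints of the two grids are at least $\ell/3$ apart. So every real number is at distance at least $\ell/6$ from all these endpoints in at least one of the grids.

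Let $\Gamma$ be a monotone path, $\mathcal I$ a finite subset of one grid, and $\xi\in\{0,1\}^{\mathcal I}$. Define the **shuffle** $\Gamma^\xi$ by starting with $\Gamma$ and processing the intervals of $\mathcal I$ from longest to shortest, as follows.

Suppose that $I=[a,b]$ is next and that the current path is $\Gamma'$. Put $\mu=\Gamma'(b)-\Gamma'(a)$. Let $x$ be the least number with $\int_{-\infty}^x\mu=(b-a)/2$, and set
$$\mu_0=\mu\mathbf 1_{(-\infty,x]},\qquad\mu_1=\mu-\mu_0 .$$
Keep the path outside $(a,b)$. Give it the value $\Gamma'(a)+\mu_{\xi(I)}$ at the midpoint of $I$, and make it affine on each half of $I$. The result is again a monotone path.

**Lemma 5.**

1. *The value $\Gamma^\xi(y)$ depends on $\xi$ only through the bits of the intervals containing $y$. If there are no such intervals, it equals $\Gamma(y)$.*
2. *If $\xi$ and $\xi'$ differ exactly at $I=[a,b]$, and $y\in I$, then*
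$$\|\Gamma^\xi(y)-\Gamma^{\xi'}(y)\|_\Sigma\ge\min\{y-a,\,b-y\}.$$

*Proof.* An interval processed before $I$ can change the values at the endpoints of $I$ only if it strictly contains $I$. By induction, when $I$ is processed these values depend only on the bits of intervals strictly containing $I$. The value at $y$ is last set by the shortest interval having $y$ in its interior, if there is one. This proves (1).

For (2), the endpoint values of $I$, and hence $\mu$ and $x$, are the same in both shuffles. Later steps do not change the values at the endpoints or at the midpoint of $I$.

Suppose that $y$ lies in the left half of $I$. Then $\Gamma^\xi(y)-\Gamma^\xi(a)$ lies between $0$ and $\mu_{\xi(I)}$ and has integral $y-a$. The same holds for $\xi'$. One of these two functions is supported to the left of $x$, and the other to the right. So their integrals over $(-\infty,x]$ differ by $y-a$. If $y$ lies in the right half, use $\Gamma^\xi(b)-\Gamma^\xi(y)$ instead. ∎

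## 4. The embedding associated with disjoint regions

A **region** is a nonempty connected set $U$ of tree nodes that does not contain the root. Its **top** is its node closest to the root. Let $A_U$ be the bag of the parent of the top. Put
$$N=k!+1,\qquad c_0=\frac1{2304\,k(2k+1)N^2}.$$

**Proposition 6.** *Let $\mathcal U$ be a family of pairwise disjoint regions, with a $1$-Lipschitz function $g_U:V\to\mathbb R$ for each $U\in\mathcal U$. There is an admissible $\rho$ with the following property. Let $t\in U\in\mathcal U$, $u\in B_t$, $v\in V$ and $w>0$. Then $\rho(u,v)\ge c_0w$ in each of these cases:*

**(a)** *$v\in B_t$, $\ |g_U(u)-g_U(v)|\ge w$, and $d(u,A_U)\ge w$.*

**(b)** *Some proper ancestor $s\in U$ of $t$ lies on the tree path from $t$ to a node whose bag contains $v$, and $|g_U(u)-g_U(b)|\ge w$ for all $b\in B_s$.*

*Proof.*

**Step 1: perturbations vanishing on $A_U$.** Fix $U$, and write $g=g_U$ and $h=d(\cdot,A_U)$. Define $\Phi_0=h$ and, for $a\in A_U$,
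$$\Phi_a(x)=\operatorname{median}\{-2h(x),\ g(x)-g(a),\ 2h(x)\}.$$
All these functions vanish on $A_U$, and each $\Phi_a$ is $2$-Lipschitz. We claim that for all $x,y\in V$,
$$\max_{\alpha\in\{0\}\cup A_U}|\Phi_\alpha(x)-\Phi_\alpha(y)|\ge\min\{|g(x)-g(y)|,\ h(x)/3\}.\tag{1}$$

If $h(y)\le2h(x)/3$, use $\Phi_0$. Otherwise let $a\in A_U$ be nearest to $x$. Then $\Phi_a(x)=g(x)-g(a)$, which has absolute value at most $h(x)$. Either $\Phi_a(y)=g(y)-g(a)$, or $|\Phi_a(y)|=2h(y)>4h(x)/3$. Both alternatives give (1).

Choose independent coefficients $\theta_{U,\alpha}$, uniform in $\{\frac1{4k},\frac2{4k},\dots,1\}$, and put
$$\gamma_U=\frac1{2k+1}\sum_\alpha\theta_{U,\alpha}\Phi_\alpha .$$
This function is $1$-Lipschitz and vanishes on $A_U$.

Also choose a fair bit $\chi_U$ for each region, and a fair bit $\zeta_{t,I}$ for each node $t$ and each interval $I$ of either grid. All choices are independent.

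**Step 2: the construction.** Each node $t$ receives a *state* $(f_i,\Gamma_i)_{i=1}^N$, consisting of functions $f_i:V\to\mathbb R$ and monotone paths $\Gamma_i$. The state defines a map
$$F_t=N^{-2}\sum_{i=1}^N\Gamma_i\circ f_i:V\to\mathcal S .$$
At the root, take $f_i=0$ and $\Gamma_i(y)=y\mathbf 1_{[0,1]}$. Any other node that lies in no region copies the state of its parent.

To define the states on a region $U$, start with the state at the parent of its top. Since $N>k!$, two of its functions, $f_i$ and $f_{i'}$ with $i\ne i'$, are nondecreasing along a common ordering of $A_U$. Choose them by a fixed rule that looks only at the functions and at $A_U$. Let $\bar f$ and $\Gamma$ be given by Lemma 4, and put
$$f_U=\bar f+\gamma_U .$$

Let $\mathcal I_U$ consist of the intervals of $\mathcal D_{\chi_U}$ that

- meet $f_U(V)$,
- miss $f_U(A_U)$, and
- have length in $[\Delta/2,\Delta)$ for some positive distance $\Delta$ between two points of $f_U(V)$.

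This is a finite set. For $t\in U$ and $I\in\mathcal I_U$, define from the top downwards
$$\xi_t(I)=\begin{cases}\zeta_{t,I}&\text{if }I\cap f_U(B_{t^-})=\emptyset,\\ \xi_{t^-}(I)&\text{otherwise.}\end{cases}\tag{2}$$
At the top of $U$, the first case always applies. The state at $t\in U$ is obtained from the starting state by replacing the entries $i$ and $i'$ with
$$(f_U,\ \Gamma^{\xi_t})\qquad\text{and}\qquad(\bar f-\gamma_U,\ \Gamma).$$

The functions in all states depend only on the coefficients $\theta$. The function $\bar f$ used for $U$ is independent of the coefficients $\theta_{U,\alpha}$. The whole construction has finitely many outcomes.

**Step 3: the upper bound.** Every state satisfies the following form of the invariant of [O1]:
$$\operatorname{Lip}\Big(\sum_{j\in J}f_j\Big)\le|J|(N-|J|)\qquad(J\subseteq\{1,\dots,N\}).$$
It holds at the root. An update changes the sum over $J$ only if $J$ contains exactly one of $i,i'$. In that case the new sum is $\pm\gamma_U$ plus the average of the old sums over $J\setminus\{i,i'\}$ and $J\cup\{i,i'\}$. With $p=|J|$, its Lipschitz constant is at most
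$$1+\tfrac12\big[(p-1)(N-p+1)+(p+1)(N-p-1)\big]=p(N-p).$$
In particular $\operatorname{Lip}(f_j)\le N-1$ for all $j$. So every $F_t$ is $1$-Lipschitz for $\|\cdot\|_1$.

Next, $F_t=F_{t^-}$ on $B_{t^-}$. Outside the regions this is immediate. At the top of a region it follows from Lemma 4, the vanishing of $\gamma_U$ on $A_U$, and Lemma 5(1). At the other nodes of a region it follows from (2) and Lemma 5(1).

We may therefore define $F(x)=F_t(x)$ for any $t$ with $x\in B_t$. Each edge lies in a bag, so $F$ is $1$-Lipschitz on edges, and hence on $V$. Let $\rho$ be the resulting admissible pseudometric.

**Step 4: the lower bound.** In case (a), put $S=A_U\cup\{v\}$. In case (b), put $S=A_U\cup B_s$, and note that (Sep) gives $d(u,A_U)\ge d(u,B_s)\ge w$. In both cases $|S|\le2k$.

For every $b\in S$ there is an index $\alpha$ with $|\Phi_\alpha(u)-\Phi_\alpha(b)|\ge w/3$. For $b\in A_U$ take $\alpha=0$, and for the other points use (1). Condition on all coefficients except $\theta_{U,\alpha}$. The $4k$ possible values of $f_U(u)-f_U(b)$ are then spaced at least
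$$\sigma=\frac{w}{12k(2k+1)}$$
apart. At most one of them has absolute value less than $\sigma/2$. By a union bound, with probability at least $1/2$,
$$\Delta:=\min_{b\in S}|f_U(u)-f_U(b)|\ge\sigma/2 .$$

Fix coefficients for which this holds. Let $\ell$ be the power of $2$ in $[\Delta/2,\Delta)$, so that $\ell\ge\sigma/4$. With probability at least $1/2$ over $\chi_U$, the point $f_U(u)$ lies in an interval $I\in\mathcal D_{\chi_U}$ of length $\ell$, at distance at least $\ell/6$ from its endpoints. Fix all the grid choices so that this holds. Then $I$ misses $f_U(S)$, and $I\in\mathcal I_U$.

Let $t^*$ be the last node on the path from the top of $U$ to $t$ at which the first case of (2) applies to $I$. Then $\xi_t(I)=\zeta_{t^*,I}$. Flipping $\zeta_{t^*,I}$ changes the state at $t$ only through the single bit $\xi_t(I)$. By Lemma 5(2), this changes $F(u)$ by at least $\sigma/(24N^2)$ in the summing norm.

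The flip does not change $F(v)$:

- In case (a), $F(v)=F_t(v)$ and $f_U(v)\notin I$, so Lemma 5(1) applies.
- In case (b), let $s'$ be the child of $s$ towards $t$. Since $I$ misses $f_U(B_s)$, the node $t^*$ is a descendant of $s'$. The flip affects only states at descendants of $t^*$. But $v$ lies in the bag of a node that is not a descendant of $s'$.

So, whatever the other bits are, at least one value of $\zeta_{t^*,I}$ gives $\|F(u)-F(v)\|_\Sigma>0$, and by the triangle inequality the average over its two values is at least $\sigma/(48N^2)$. Therefore
$$\rho(u,v)\ge\frac14\cdot\frac{\sigma}{48N^2}=c_0w.\qquad∎$$

To apply the proposition to overlapping regions, we use the following observation.

**Lemma 7.** *If every node lies in at most $m$ members of a finite indexed family of regions, the family splits into $m$ subfamilies of pairwise disjoint regions.*

*Proof.* Colour the regions greedily, in order of nondecreasing depth of their tops. An earlier region that meets $U$ contains the top of $U$. So at most $m-1$ colours are forbidden for $U$. ∎

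## 5. A bounded list of distance functions

Put $K=k^2+1$. We assign to each node $t$ an ordered list $L_t$ of distinct vertices. At the root, the list consists of the single vertex of the bag.

For any other node $t$, consider the family of sets
$$\mathcal B_t=\{V\}\cup\{\operatorname{Ball}(x,d(x,y)/4):x,y\in B_t,\ x\ne y\}.$$
An entry of $L_{t^-}$ is **protected at $t$** if, for some member of $\mathcal B_t$, it is the first entry of $L_{t^-}$ in that set. Obtain $L_t$ from $L_{t^-}$ in three steps:

1. Replace each unprotected entry, in its position, by a nearest vertex of $B_t$.
2. Append all vertices of $B_t$.
3. Delete repetitions, keeping first occurrences.

Then $B_t\subseteq L_t$ and $|L_t|\le|\mathcal B_t|+k\le K$. Every entry of $L_t$ belongs to the bag of an ancestor of $t$.

Say that $z$ is **present** at a non-root node $t$ if $z\in L_t\cup L_{t^-}$. At most $2K$ vertices are present at any node.

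**Lemma 8.** *Let $t_0,\dots,t_n$ be non-root nodes, each a child of the previous one. Let $u\in B_{t_n}$, and suppose that $r=d(u,B_{t_0})>0$. There are indices $0=j_0<\dots<j_q=n$, with $q\le2K$, and vertices $z_0,\dots,z_{q-1}$ with the following property. Whenever $j_i\le j\le j_{i+1}$, the vertex $z_i$ is present at $t_j$, and*
$$d(z_i,b)\ge d(z_i,u)+r\quad\text{for all }b\in B_{t_j}\text{ with }d(u,b)\ge18^Kr.\tag{3}$$

*Proof.* Call $z$ *$H$-good at time $j$* if it belongs to the bag of an ancestor of $t_j$ and
$$d(z,b)\ge d(z,u)+\min\{d(u,b)-H,\ r\}\qquad(b\in B_{t_j}).\tag{4}$$
Such a vertex remains $H$-good at all later times. Indeed, a shortest path from $z$ to a vertex of a later bag meets $B_{t_j}$, and the right side of (4) is $1$-Lipschitz in $b$.

We follow one entry $z$ of $L_{t_j}$ as $j$ increases, together with a number $D\ge r$. There are two modes.

- In the *near* mode, $d(z,u)\le D$. By the triangle inequality, $z$ is then $2D$-good.
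- In the *remote* mode, $z$ is $18D$-good.

Start in the near mode with $D=r$ and a vertex of $B_{t_0}$ nearest to $u$. At time $j\ge1$, change nothing if $z$ is protected at $t_j$. Otherwise switch as follows.

*From near to remote.* By (Sep), there is $x\in B_{t_j}$ with $d(x,u)\le r$. Thus $d(x,z)\le2D$. Put
$$\lambda=\min\{d(x,y):y\in B_{t_j},\ d(x,y)\ge8D\},$$
with $\lambda=\infty$ if the set is empty. The set $\operatorname{Ball}(x,\lambda/4)$, read as $V$ when $\lambda=\infty$, belongs to $\mathcal B_{t_j}$ and contains $z$. Let $z'$ be the first entry of $L_{t_{j-1}}$ in this set. It is protected, so it strictly precedes $z$.

We check that $z'$ is $18D$-good at time $j$. Let $b\in B_{t_j}$. If $d(x,b)<8D$, then $d(u,b)\le9D$, and
$$d(z',b)-d(z',u)\ge-d(u,b)\ge d(u,b)-18D.$$
Otherwise $d(x,b)\ge\lambda\ge8D$, and
$$d(z',b)-d(z',u)\ge\frac{3\lambda}4-\Big(\frac\lambda4+r\Big)\ge r.$$
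Now follow $z'$ in the remote mode, with the same $D$.

*From remote to near.* The entry $z$ is replaced by a nearest vertex $z'\in B_{t_j}$. A shortest path from $z$ to $u$ meets $B_{t_j}$, so $d(z,z')\le d(z,u)$. Applying (4) with $b=z'$ and $H=18D$ gives $d(u,z')\le18D$. Now follow $z'$ in the near mode, and replace $D$ by $18D$.

The position of the followed entry in the list never increases. It strictly decreases at every switch from near to remote. So there are at most $K-1$ such switches, and at most $2K-2$ switches in all.

It follows that the followed entry is always $H$-good with $H=2\cdot18^{K-1}r$. Since $H+r\le18^Kr$, inequality (4) implies (3).

Let $j_1,\dots,j_{q-1}$ be the switching times less than $n$, and let $z_i$ be the entry followed from time $j_i$. It lies in $L_{t_j}$ for $j_i\le j<j_{i+1}$. It is therefore present at $t_j$ for $j_i\le j\le j_{i+1}$, and it is $H$-good at all these times. ∎

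## 6. Proof of Theorem 2

Set
$$c_1=2^{-k-2}\eta c_0,\qquad\delta=c_1/8,\qquad M=8\cdot18^K\delta^{-4K}.$$
We apply Proposition 6 to two families of regions.

**Source regions.** For each $z\in V$, take the connected components of the set of non-root nodes at which $z$ is present. Give each component the function $d(z,\cdot)$. Each node lies in at most $2K$ source regions.

**Scale regions.** Let $R$ be an integer power of $2$. Call a bag **$R$-critical** if two of its vertices have distance in $[R/M,MR]$. The regions of scale $R$ are the connected components of
$$\{t\ne\text{root}: B_t\text{ or }B_{t^-}\text{ is }R\text{-critical}\}.$$
Counting over all $R$, each node lies in at most $k^2(2\log_2M+1)$ scale regions. If $U$ has scale $R$, then $A_U$ is not $R$-critical. This follows from the maximality of $U$ and the fact that the root bag is a singleton.

Give all regions of scale $R$ the following random function, in the manner of Rao [Ra]. Take the partition $P$ from Fact B, give its parts independent fair bits $\varepsilon_{P(x)}\in\{0,1\}$, and put
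$$g_R(x)=\varepsilon_{P(x)}\min\{d(x,V\setminus P(x)),\ \eta R\},$$
where $d(x,\emptyset)=\infty$. This function is $1$-Lipschitz on each part. For $x,y$ in different parts, both values lie in $[0,d(x,y)]$. So $g_R$ is $1$-Lipschitz on $V$. If $|S|\le k$ and $d(u,S)\ge R$, then $S$ misses $P(u)$, and hence
$$\Pr\big[g_R(u)=\eta R\text{ and }g_R|_S=0\big]\ge2^{-k-2}.\tag{5}$$

Split each of the two families by Lemma 7, and apply Proposition 6 to each subfamily. For a subfamily of scale regions, do this for every outcome of the functions $g_R$ and average. We obtain admissible pseudometrics $\rho_1,\dots,\rho_m$, where
$$m\le2K+k^2(2\log_2M+1).$$
Let $\rho^*=\max_i\rho_i$. This is a pseudometric with $\rho^*\le d$. In particular,
$$\rho^*(u,v)\ge\rho^*(u',v)-d(u,u').\tag{6}$$

**Lemma 9.** *If $u$ and $v$ lie in the bag of a non-root node $t$, then $\rho^*(u,v)\ge\delta\,d(u,v)$.*

*Proof.* Assume $u\ne v$, and let $R$ be the power of $2$ with $4R\le d(u,v)<8R$. Then $B_t$ is $R$-critical, so $t$ lies in a region $U$ of scale $R$.

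If both $u$ and $v$ were at distance less than $R$ from $A_U$, then $A_U$ would contain two vertices at distance between $2R$ and $10R$. This is impossible because $A_U$ is not $R$-critical. So we may assume $d(u,A_U)\ge R$.

By (5) with $S=\{v\}$, case (a) of Proposition 6 holds with $w=\eta R$ with probability at least $2^{-k-2}$. Hence $\rho^*(u,v)\ge c_1R\ge\delta\,d(u,v)$. ∎

**Lemma 10.** *Let $u\in B_t$. Let $s$ be a non-root ancestor of $t$ that lies on the tree path from $t$ to a node whose bag contains $v$. Then*
$$\rho^*(u,v)\ge\delta^{4K+2}\,d(u,B_s).$$

*Proof.* Let $s=t_0,\dots,t_n=t$ be the tree path, and put $r_j=d(u,B_{t_j})$. By (Sep) this sequence is nonincreasing, and $r_n=0$. We may assume $r=r_0>0$.

Apply Lemma 8. Let $i$ be the least index with $r_{j_{i+1}}\le\delta^2r_{j_i}$, and put $r'=r_{j_i}$. Then
$$r\ge r'\ge\delta^{2i}r\ge\delta^{4K}r.$$
Let $p$ be the least index with $r_p\le\delta r'$, so that $j_i<p\le j_{i+1}$. Put
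$$C_j=B_{t_j}\cap\operatorname{Ball}(u,18^Kr).$$
It suffices to show that $\rho^*(u,v)\ge\delta^2r'$.

*Case 1: $\operatorname{diam}C_j\le\delta r'/2$ for some $j$ with $j_i\le j<p$.*

Let $g=d(z_i,\cdot)$. By (Sep), a shortest path from $z_i$ to $u$ meets $B_{t_j}$ at some vertex $b^*$. Then
$$g(b^*)=g(u)-d(b^*,u)\le g(u)-\delta r'.$$
By (3), $b^*\in C_j$. So $g\le g(u)-\delta r'/2$ on $C_j$. Again by (3), $g\ge g(u)+r$ on $B_{t_j}\setminus C_j$.

Choose $u'\in B_{t_{j_{i+1}}}$ with $d(u,u')\le\delta^2r'$. Since $\delta\le1/4$,
$$|g(u')-g(b)|\ge\delta r'/4\qquad(b\in B_{t_j}).$$
The nodes $t_j,\dots,t_{j_{i+1}}$ lie in one source region of $z_i$. Case (b) of Proposition 6, with the ancestor $t_j$, gives
$$\rho^*(u',v)\ge c_0\delta r'/4\ge2\delta^2r'.$$
By (6), $\rho^*(u,v)\ge\delta^2r'$.

*Case 2: $\operatorname{diam}C_j>\delta r'/2$ for all $j$ with $j_i\le j<p$.*

Let $R$ be the power of $2$ with $r'/4<R\le r'/2$. For all these $j$,
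$$R/M\le\delta r'/2<\operatorname{diam}C_j\le2\cdot18^Kr\le MR.$$
So the bags $B_{t_j}$ with $j_i\le j<p$ are $R$-critical. Hence $t_{j_i},\dots,t_p$ lie in one region of scale $R$.

Choose $u'\in B_{t_p}$ with $d(u,u')\le\delta r'$. Then $d(u',B_{t_{j_i}})\ge(1-\delta)r'\ge R$. By (5), case (b) of Proposition 6 holds for $u'$, with the ancestor $t_{j_i}$ and $w=\eta R$, with probability at least $2^{-k-2}$. Thus
$$\rho^*(u',v)\ge c_1R\ge2\delta r'.$$
By (6), $\rho^*(u,v)\ge\delta r'\ge\delta^2r'$. ∎

**Completion of the proof.** Let $u,v\in V$. Choose non-root nodes whose bags contain them, and let $s$ be their lowest common ancestor. The root has only one child, so $s$ is not the root. Put
$$a=d(u,B_s)+d(v,B_s).$$

If $a\ge\delta\,d(u,v)/4$, apply Lemma 10 to whichever of $u,v$ is farther from $B_s$. This gives
$$\rho^*(u,v)\ge\delta^{4K+3}d(u,v)/8.$$

Otherwise, apply Lemma 9 to vertices of $B_s$ nearest to $u$ and to $v$. With (6), this gives
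$$\rho^*(u,v)\ge\delta\big(d(u,v)-a\big)-a\ge\delta\,d(u,v)/2.$$

The admissible pseudometric $\rho=\frac1m\sum_i\rho_i$ therefore satisfies
$$\rho\ge\frac{\rho^*}m\ge\frac{\delta^{4K+3}}{8m}\,d .$$
Finally, $\log(1/\delta)=O(k\log k)$, $K=k^2+1$, and $m=O(k^5\log k)$. The coefficient is thus $\exp(-O(k^3\log k))$. This proves Theorem 2, and Lemma 3 then gives Theorem 1. ∎
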